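# The critical window for site percolation on the hypercube and for high-order components of random hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that site percolation on $\{0,1\}^n$ has a critical window of relative width $(2^n/n)^{-1/3}$, in which the rescaled component sizes converge to Aldous's Erdős–Rényi limit. We prove the corresponding theorem for percolation on transitive expanding hypergraphs. This determines the critical window of $j$-components in random $k$-uniform hypergraphs, with the width conjectured by Cooley, Kang and Koch. It also covers all transitive expanders of growing degree.

## 1. Introduction

Let $\mathbf Z_\lambda$ be the decreasing sequence of excursion lengths above past minima of $W(s)+\lambda s-s^2/2$, where $W$ is a standard Brownian motion. Aldous [1] proved that it is the limit of the component sizes of $G(n,(1+\lambda n^{-1/3})/n)$, divided by $n^{2/3}$.

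### Previous results

**Bond percolation.** Blanc-Renaudie, Broutin and Nachmias [3] obtained this limit for bond percolation on the hypercube, and Blanc-Renaudie and Nachmias [4] obtained it for high-dimensional tori. The general theorem of [3] requires a random-walk triangle diagram of size $o(1/\log V)$, where $V$ is the number of vertices. Nachmias [15, §6] asked for a scaling window on expanders of low girth.

**Site percolation.** On the hypercube, Bollobás, Kohayakawa and Łuczak [5] found the giant component at $p=(1+\varepsilon)/n$ for fixed $\varepsilon$. Reidys [17] reached $\varepsilon\ge n^{-1/3+c}$. Diskin, Krivelevich and Markbreit [11] obtained the optimal bound on the second component for fixed $\varepsilon$. On Hamming graphs of fixed dimension, Sivakoff [18] found the threshold. To my knowledge, neither the width of the window nor the order of the critical components was known for site percolation on the hypercube.

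**High-order components.** In the binomial random hypergraph $\mathcal H^k(n,p)$, join two $j$-sets if they lie in a common hyperedge. The resulting $j$-components have threshold
$$\hat p=\Big[\Big(\tbinom kj-1\Big)\tbinom n{k-j}\Big]^{-1}$$
by [10]. Cooley, Kang and Koch [9] found the size of the giant at $(1+\varepsilon)\hat p$ when $\varepsilon^3n^j\to\infty$ and $\varepsilon^2n^{1-c}\to\infty$. They conjectured a window of relative width $n^{-j/3}$, containing several components of order $n^{2j/3}$. Part of the subcritical range is treated in [8]. The scaling limit was known only for $j=1$ [6].

### New results

Write $\mathcal C_1,\mathcal C_2,\dots$ for the components in decreasing order of size. Convergence of sequences is in distribution in $\ell^2$.

**Theorem 1.** Consider site percolation on $\{0,1\}^n$, and put $N=2^n/n$. There is $p_c=1/n+O(n^{-2})$ such that, for every $\lambda\in\mathbb R$ and $p=p_c(1+(\lambda+o(1))N^{-1/3})$,
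$$N^{-2/3}(|\mathcal C_i|)_{i\ge1}\Longrightarrow\mathbf Z_\lambda .$$

Now fix $r\ge2$ and put $\beta=r-1$. Take a sequence of vertex-transitive $r$-uniform hypergraphs with $N$ vertices and degree $D$. Define the stochastic matrix $A$ by $A(x,x)=0$ and $A(x,y)=\operatorname{codeg}(x,y)/(\beta D)$ for $x\ne y$. Keep each hyperedge independently with probability $p$.

**Theorem 2.** Suppose that $\alpha:=\max A(x,y)\to0$, and that the second largest eigenvalue of $A$ is at most $1-\gamma$ for a fixed $\gamma\in(0,1)$. There is $p_c$ with
$$1\le\beta Dp_c\le1+O(\alpha)+o(N^{-1/3})$$
such that, for every $\lambda\in\mathbb R$ and $p=p_c(1+(\lambda+o(1))N^{-1/3})$,
$$N^{-2/3}(|\mathcal C_i|)_{i\ge1}\Longrightarrow\beta^{-1/3}\,\mathbf Z_{\beta^{-2/3}\lambda}.$$
Moreover, if $e(\mathcal C)$ counts the hyperedges of $\mathcal C$, then $\sum_i(\beta e(\mathcal C_i)-|\mathcal C_i|)^2=o_{\mathbb P}(N^{4/3})$.

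By monotonicity, in both theorems $N^{-2/3}|\mathcal C_1|$ tends in probability to $0$ below the window and to $\infty$ above it.

**Corollary 3.** Theorem 2 applies to:

- **(a)** the $j$-components of $\mathcal H^k(n,p)$ for all fixed $1\le j<k$, with $N=\binom nj$, $r=\binom kj$ and $D=\binom{n-j}{k-j}$;
- **(b)** bond percolation on any vertex-transitive graphs with degree tending to infinity and spectral gap bounded below;
- **(c)** site percolation on the Hamming graph $[n]^d$ for fixed $d\ge2$, with $N=dn^{d-1}$, $r=d$, $D=n$ and component sizes $e(\mathcal C_i)$.

*Proof.* In (b), take $r=2$, so that $\alpha=1/D$. In (a), the vertices are $j$-sets and the hyperedges are $k$-sets. In (c), the vertices are axis-parallel lines and the hyperedges are sites. In both cases $\alpha=O(1/n)$. Changing one element or coordinate at a time shows that the $j$-th, respectively $d$-th, power of $(I+A)/2$ has all entries at least $c/N$. This gives the spectral gap. ∎

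Part (a) proves the critical-window assertion of the conjecture in [9] once the window is centred at $p_c$. We have $\beta D\hat p=1-(j(k-j)+o(1))/n$. So $\hat p$ lies in the window for $j\le3$ and below it for $j\ge4$, where recentring is therefore necessary. I do not treat the other assertion of that conjecture, on the asymptotic size of the giant just above the window.

Part (b) has no girth assumption. It includes bounded-degree transitive expanders with each vertex blown up to a slowly growing clique, which fail the hypothesis of [3].

### Method and credit

A related approach is Clancy's analysis of critical random intersection graphs [7]. He studies a clustered graph through its bipartite incidence graph, whose two sides are met in size-biased order. Extending Janson [14], he controls susceptibility by counting alternating paths.

Our proof resembles this in two places. Alternating paths in the deterministic incidence graph give the first subcritical estimates. Then we regard critical percolation as a random intersection graph whose individuals are barely subcritical clusters and whose communities are sprinkled sites or hyperedges. Size-biased sampling is exact in [7]. Here we prove that it holds approximately (Lemma 7), and a second alternating path count shows that the error is harmless (Lemma 8).

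Sprinkling from barely subcritical clusters, with a Frobenius-norm comparison, is due to [3]. The tree-graph and triangle arguments go back to [2], and cutting paths at the mixing time comes from [13].

The main new ingredient is Proposition 5. Path counting loses a factor $N^{o(1)}$, which is too much near the window. We remove that loss with a matrix Riccati inequality for the two-point function.

## 2. Notation and standard inequalities

Both models are site percolation on a graph $\mathsf G$ whose nodes are *points* and *switches*. Switches are open independently with probability $p$.

- In the **cube model**, $\mathsf G$ is the hypercube and every node is both a point and a switch. Put $V=2^n$, $D=r=n$, $\beta=1$, $a=p$ and $\alpha=1/n$. Let $A$ be the simple random walk matrix.
- In the **hypergraph model**, $\mathsf G$ is the incidence graph. Points are vertices and are always open. Switches are hyperedges. Put $V=N$ and $a=1$.

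Thus there are $V$ points, each open with probability $a$. A point has $D$ neighbouring switches, and a switch has $r$ neighbouring points. The size $|B|$ of a set of nodes is its number of points.

We use the parameter $t=\beta Dp$, and primes on functions denote $t$-derivatives. All estimates are for $t\le2$ and large $N$. Constants $c,C$ may depend on $\lambda$ and, in the hypergraph model, on $r$ and $\gamma$.

Write $z\to y$ if there is a self-avoiding path from $z$ to $y$, possibly trivial, whose nodes other than $z$ are open. For points $x,y$, put
$$\mathcal C(x)=\{z:x\to z\},\qquad\tau(x,y)=\mathbb P(x\to y),\qquad\tau^\circ=\tau-I,\qquad\chi=\mathbb E|\mathcal C(x)|.$$
The matrix $\tau$ is symmetric with row sums $\chi$. Summing over open clusters,
$$\mathbb E\sum_{\mathcal C}|\mathcal C|f(|\mathcal C|)=aV\,\mathbb Ef(|\mathcal C(x)|).$$
By transitivity, products of $A$ and $\tau$ have constant diagonal. Matrix inequalities are entrywise. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\bar A=I+A$.

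We use the van den Berg–Kesten–Reimer (BK) inequality: on a finite product space, the probability that events occur on disjoint sets of coordinates is at most the product of their probabilities. It gives
$$\tau\le I+tA\tau,\qquad\sum_{\text{nodes }y}\mathbb P(z\to y)\le C\chi\quad\text{for every node }z.\tag{1}$$

In the hypergraph model, three connected points are joined by disjoint paths meeting at a point or at a switch. Hence
$$\sum_{\text{points }y}\mathbb P(u\to z,\ u\to y)\le\chi\,\big(\tau^2+(r-2)t\,\tau A\tau\big)(u,z).\tag{2}$$
In the cube model the same holds with only the term $\tau^2$. A tree joining $x$ to $h$ points splits into at most $2h-1$ paths. So in both models
$$\mathbb E|\mathcal C(x)|^2\le(1+(\beta-1)t)\chi^3,\qquad\mathbb E|\mathcal C(x)|^h\le C\chi^{2h-1}\quad(h\le5).\tag{3}$$

## 3. Branching at points and switches

A *branch* at a node $w$ is an open cluster of $\mathsf G-w$ adjacent to $w$. Let
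$$F_h(w)=\mathbb E\sum|B_1|\cdots|B_h|,$$
where the sum is over ordered $h$-tuples of distinct branches at $w$.

Define the triangle diagram
$$\nabla=V^{-1}\operatorname{tr}(A\tau A_1\tau A_2\tau),$$
where $(A_1,A_2)=(A,I+nA)$ in the cube model and $A_1=A_2=\bar A$ in the hypergraph model. It increases with $t$.

**Lemma 4.** Let $h\in\{2,3\}$.

1. For a point $w$, $F_h(w)\ge(\chi-1)^h-C\nabla\chi^h$. In the cube model, $\nabla$ may be replaced by $t^2\nabla$.
2. In the hypergraph model, the average of $F_h(s)$ over switches is at least $\big(r(r-1)\cdots(r-h+1)-C\nabla\big)\chi^h$.
3. In both models,
$$0\le\tau'\le\tau A\tau,\qquad(1-C\nabla)\chi^2\le\chi'\le\chi^2.\tag{4}$$

*Proof of 1.* Let $\bar B$ be $B$ together with its neighbours in $\mathsf G-w$. The event that $B$ is a branch depends only on $\bar B$. For a deterministic set $B$, let $\ell(B)$ be the expected number of points $y$ such that $w\to y$ by a path meeting $\bar B$.

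Given that $B_1,\dots,B_{h-1}$ are branches, the expected total size of the other branches lies between $\chi-1-\sum_i\ell(B_i)$ and $\chi-1$. Hence $F_1=\chi-1$ and
$$F_h\ge(\chi-1)F_{h-1}-(h-1)\chi^{h-2}\,\mathbb E\sum_B|B|\ell(B).$$

In the cube model, BK gives
$$\ell(B)\le\chi\sum_{z\in B}(\tau^\circ A_2)(w,z),\qquad\mathbb E\sum_B|B|\mathbf 1_{z\in B}\le\chi\,(\tau^\circ\tau)(w,z).$$
The second bound holds because two points of one branch are joined to $w$ by a tree branching at a node other than $w$. Since $\tau^\circ\le tA\tau$, we get $\mathbb E\sum_B|B|\ell(B)\le t^2\nabla\chi^2$.

In the hypergraph model, a path meeting $\bar B$ uses a switch adjacent to a point of $B$. For points $u,z$, BK gives
$$\sum_y\mathbb P(u\to y\text{ through a switch adjacent to }z)\le C\chi\,(\tau\bar A)(u,z).\tag{5}$$
Off the diagonal, $\tau\bar A\le3\tau A$. So (2) and (5) give
$$\mathbb E\sum_B|B|\ell(B)\le C\chi^2(\tau A\tau\bar A\tau)(w,w)\le C\nabla\chi^2 .$$

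*Proof of 2.* For $u\in s$, let $B_u$ be the branch at $s$ containing $u$. Put $Y_u=|B_u|$ if $B_u$ contains no other point of $s$, and $Y_u=0$ otherwise. Then $F_h(s)\ge\sum\mathbb E[Y_{u_1}\cdots Y_{u_h}]$, summed over distinct $u_1,\dots,u_h\in s$.

Condition on $B_{u_1},\dots,B_{u_{i-1}}$, with $Y_{u_1}\cdots Y_{u_{i-1}}\neq0$. Outside their closures the configuration has its original law. In an unconditioned copy, discard the cluster of $u_i$ if it contains another point of $s$, and discard the points reached through those closures. All remaining points count towards $Y_{u_i}$. By (2) and (5), its conditional expectation is at least
$$\chi-C\chi\sum_{v\in s\setminus\{u_i\}}(\tau\bar A\tau)(u_i,v)-C\chi\sum_{l<i}\sum_{z\in B_{u_l}}(\tau\bar A)(u_i,z),$$
and it is at most $\chi$. Induction on $i$, using (2) again, gives
$$\mathbb E[Y_{u_1}\cdots Y_{u_h}]\ge\chi^h-C\chi^h\sum_{u\ne v\in s}(\tau\bar A\tau\bar A\tau)(u,v).$$
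The last sum has average $r(r-1)\nabla$ over the $DV/r$ switches.

*Proof of 3.* In the hypergraph model, $s$ is pivotal for $x\to y$ exactly when $x,y$ lie in distinct branches at $s$. Russo's formula and BK give $\tau'\le\tau A\tau$. Also $\chi'=(\beta DV)^{-1}\sum_sF_2(s)$, so part 2 gives the lower bound.

In the cube model, Russo's formula reads
$$t\tau'(x,y)=\tau^\circ(x,y)+\sum_w\mathbb P(x,y\text{ lie in distinct branches at }w).$$
Thus $t\tau'\le\tau\tau^\circ\le t\,\tau A\tau$ and $t\chi'=\chi-1+F_2$. For $g=1-1/\chi$, part 1 gives $tg'\ge g-Ct^2\nabla$, that is, $(g/t)'\ge-C\nabla$. Since $g/t\to1$ as $t\to0$, we get $g/t\ge1-C\nabla$. Therefore $\chi'/\chi^2=g'\ge1-C\nabla$. ∎

Integrating (4) gives
$$1\le t+\frac1{\chi(t)}\le1+C\int_0^t\nabla.\tag{6}$$

## 4. The two-point matrix below the window

Put $\omega=\min(\alpha^{-1/3},\log N)$ and $\delta=\omega^{-3}$. Then $\omega\to\infty$, and $\alpha$, $p$ and every fixed negative power of $N$ are $O(\delta)$.

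The function $\chi$ increases continuously from $1$ to $V$. Define $t_0$, $t_*$ and $p_c$ by
$$\chi(t_0)=N^{0.28},\qquad\chi_*:=\chi(t_*)=N^{1/3}/\omega,\qquad\beta Dp_c=t_*+1/\chi_*.$$

**Proposition 5.** We have $\nabla(t_*)=O(\delta)$ and $1\le\beta Dp_c\le1+O(\alpha)+o(N^{-1/3})$. Moreover,
$$\operatorname{tr}\tau^4\le(1+C\delta)\chi^4\ \text{ on }[t_0,t_*],\qquad\|\tau(t_*)-\tau(t_0)\|_F\le(1+C\delta)\chi_*.\tag{7}$$

*Proof.* **Step 1: path counting up to $t_0$.** Let $\varepsilon=\alpha^{1/3}\ge N^{-1/3}$. In the cube model take $R=A$ and $T=\lceil n\log n\rceil$. In the hypergraph model take $R=\bar A/2$ and $T=\lceil(2/\gamma)\log V\rceil$.

All entries of $R^T$ are at most $3/V$. In the hypergraph model this follows from the gap. For the cube, the Fourier expansion bounds them by $2V^{-1}(1+e^{-2T/n})^n$. Both $T$ and $(1+\varepsilon)^T$ are $N^{o(1)}$.

For $t\le1+\varepsilon$, (1) implies $\tau\le I+(1+\varepsilon)R\tau$. Iterating,
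$$\tau(x,y)\le L(x,y)+N^{o(1)}\chi/V,\qquad L=\sum_{i<T}(1+\varepsilon)^iR^i.\tag{8}$$
The row sums of $L$ are $N^{o(1)}$, and $L^3\le\sum_{i\le3T}(i+1)^2(1+\varepsilon)^iR^i$. We claim that
$$(AA_1A_2L^3)(x,x)\le C\alpha+N^{-1+o(1)}.\tag{9}$$

For the cube, the left side is at most
$$\frac1n+Cn\sum_{l=2}^{2T}l^2(1+\varepsilon)^{2l}A^{2l}(x,x).$$
Pairing the steps of a closed walk gives $A^{2l}(x,x)\le(2l-1)!!/n^l\le(l/n)^l$. The terms with $l\le n/4$ therefore sum to $O(n^{-2})$. Since $A^{2l}(x,x)$ decreases in $l$, the others sum to at most $4^{-\lfloor n/4\rfloor}N^{o(1)}$.

For hypergraphs, $AA_1A_2=4AR^2$. Each row of $A$ has squared norm at most $\alpha$, so $(A^2R^l)(x,x)\le V^{-1}+\alpha(1-\gamma/2)^l$. The identity $R^i=2^{-i}I+\sum_{l<i}2^{l-i}AR^l$ then gives
$$(AR^i)(x,x)\le V^{-1}+\alpha i(1-\gamma/2)^i.$$
Summing proves (9).

By (8) and (9), for $t\le1+\varepsilon$,
$$\nabla\le C\alpha+N^{o(1)}\chi^3/N,\qquad\operatorname{tr}\tau^4\le N^{o(1)}(N+\chi^4).\tag{10}$$
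Up to time $\min(t_0,1+\varepsilon)$ we thus have $\nabla=o(1)$, and so $dt\le2\chi^{-2}d\chi$. Hence on that interval
$$\int_0^t\nabla\le C\alpha+N^{-0.43}=o(\varepsilon).\tag{11}$$
Now (6) forces $t_0<1+\varepsilon$.

**Step 2: an initial gap.** Let $\mu$ be the norm of $\tau$ on the orthogonal complement of the constants, and let $\rho=\mu/\chi\le1$. We find $t_1$ with $\chi(t_1)=N^{o(1)}$ and $\rho(t_1)\le1-c$. For $t_1<1$, (1) gives $\tau(t_1)\le G:=(I-t_1A)^{-1}$.

For hypergraphs take $t_1=1/2$. By (6), $\chi=2-o(1)$. The matrix $G-\tau$ is symmetric and nonnegative with row sums $o(1)$. So $\mu\le2/(1+\gamma)+o(1)$.

For the cube take $t_1=1-1/n$. By (6) and (11), $bn\le\chi\le n$ for a constant $b>0$. The nontrivial eigenvalues of $\tau$ are
$$\hat\tau(S)=\sum_x\tau(0,x)(-1)^{\sum_{i\in S}x_i},\qquad\emptyset\ne S\subseteq[n].$$
By (1), the masses of $\tau(0,\cdot)$ on the two parity classes differ by at most $1$. So $|\hat\tau([n])|\le1$.

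For any other $S$, choose $i\in S$ and $j\notin S$. Swapping these coordinates cancels the terms with $x_i\ne x_j$. Writing $|x|$ for the Hamming weight, symmetry gives
$$|\hat\tau(S)|\le\chi-\sum_x\tau(0,x)\frac{2|x|(n-|x|)}{n(n-1)}.\tag{12}$$
We have $G(0,x)=\int_0^\infty e^{-u/n}\,\mathbb P(X_{t_1u}=x)\,du$, where $X$ is the rate-one walk from $0$ and $|X_u|\sim\operatorname{Bin}(n,(1-e^{-2u/n})/2)$. For a constant $b_1>0$, uniformly in $u\ge bn/4$, we have $|X_{t_1u}|\in[b_1n,3n/4]$ with probability $1-o(1)$. The mass of $\tau(0,\cdot)$ outside this range is therefore at most $bn/4+o(n)\le\chi/2$. Now (12) gives $\rho(t_1)\le1-c$.

**Step 3: the gap improves and the loss in (10) decays.** Fix a small constant $c_0>0$. Let $\bar t$ be the largest $t\le\min(t_*,2)$ with $\nabla(t)\le c_0$. Then $\bar t\ge t_0$. We work on $[t_1,\bar t]$ in the variable $u=\log\chi$.

By (4), $\tau A\tau-\tau'$ is symmetric and nonnegative with row sums at most $C\nabla\chi^2$. Its norm obeys the same bound. So the Lipschitz function $\mu$ satisfies $\mu'\le\mu^2+C\nabla\chi^2$ almost everywhere, and
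$$\frac{d\rho}{du}=\frac{\mu'}{\chi'}-\rho\le\rho^2-\rho+C\nabla.$$
For small $c_0$, the right side is bounded above by a negative constant when $1/2\le\rho\le1-c$. Hence, after a bounded interval of $u$, we have $\rho\le1/2$, and this persists. In particular it holds once $\chi\ge N^{1/4}$.

Write $\operatorname{tr}\tau^4=(1+\xi)\chi^4$, with $\xi\ge0$. Using (4) and an eigenbasis of $\tau$,
$$(\operatorname{tr}\tau^4)'\le4\operatorname{tr}(\tau^5A)\le4\chi^5(1+\rho\xi).$$
For $\chi\ge N^{1/4}$ and small $c_0$, this gives
$$\frac{d\xi}{du}\le4(1+C\nabla)(1+\xi/2)-4(1+\xi)\le-\xi+4C\nabla.$$
By (10), $\xi\le N^{o(1)}$ when $\chi=N^{1/4}$. Since $\nabla$ increases,
$$\xi\le N^{-0.02}+C\nabla\qquad\text{on }[t_0,\bar t].\tag{13}$$

**Step 4: closing the argument.** Differentiate $\nabla$ and use (4). Each of the three resulting traces has four factors $\tau$. Hölder's inequality for Schatten norms gives, on $[t_0,\bar t]$,
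$$\nabla'\le3V^{-1}\|A_1\|\|A_2\|\operatorname{tr}\tau^4\le C\chi^4/N\le C\chi^2\chi'/N.$$
Together with (10) at $t_0$, this yields
$$\nabla\le C\alpha+N^{-0.15}+C\chi^3/N=O(\delta).\tag{14}$$
So $\nabla(\bar t)<c_0$, and $\bar t<2$ by (6). Hence $\bar t=t_*$.

Integrating (14) and adding (11) gives $\int_0^{t_*}\nabla\le C(\alpha+N^{-0.43}+\chi_*^2/N)$. With (6), this locates $p_c$.

The first part of (7) follows from (13). For the second, integrate
$$\|\tau'\|_F\le\|\tau A\tau\|_F\le(\operatorname{tr}\tau^4)^{1/2}\le(1+C\delta)\chi'.\qquad∎$$

## 5. Two bounds inside the window

From now on $p$ is as in the theorems, so
$$t=t_*+(\omega+\lambda+o(1))N^{-1/3}.$$
In particular $0<t-t_*\le2/\chi_*$. At both times $aV=(1+O(\delta))N$. For an integer $K$, put $\chi_K=\mathbb E\min(|\mathcal C(x)|,K)$.

**Lemma 6.** If $N^{0.6}\le K\le\chi_*^2$, then $\chi_K(t_*)\le\chi_K(t)\le C\sqrt K$. Also $\chi(t)\le N^{1/3+o(1)}$.

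*Proof.* We use a decision-tree bound, as in [16, 12]. Starting from $x$, query the switches adjacent to points already found, one at a time. Stop when none remain or at least $K$ points have been found. This determines $Y=\min(|\mathcal C(x)|,K)$ with at most $DY$ queries.

Let $H$ be the sum of $\mathbf 1_{\rm open}-p$ over the queried switches. For any $p$, differentiating the probability of each transcript and using orthogonality of martingale increments give
$$\frac d{dp}\mathbb EY=\frac{\mathbb E[YH]}{p(1-p)},\qquad\mathbb EH^2\le p(1-p)D\,\mathbb EY.\tag{15}$$
Since $\mathbb EY^2\le K\,\mathbb EY$, Cauchy–Schwarz gives $(\log\chi_K)'\le2\sqrt K$ on $[1/2,2]$.

Choose $t_K$ with $\chi(t_K)=\sqrt K$. By (4) and (6), $t_K\ge1/2$ and $t-t_K\le4/\sqrt K$. Thus $\chi_K(t)\le e^8\sqrt K$.

For the second claim, take $K=\lfloor\chi_*^2\rfloor$ and $d_0=\lceil\log V\rceil$. The open subgraph has maximum degree at most $d_0$, except with probability at most $V2^{d_0}/d_0!\le V^{-2}$.

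On that event, every cluster of size at least $K$ can be partitioned into connected pieces with sizes in $[K,(d_0+2)K]$. To do so, root a spanning tree and repeatedly cut off a minimal descendant subtree of size at least $K$. Merge the final remainder with the last piece.

For points in different pieces, the events of lying in a cluster of size at least $K$ occur disjointly. Counting connected pairs and using BK,
$$aV\chi(t)\le(d_0+2)\,aV\chi_K(t)+\big(aV\chi_K(t)/K\big)^2+1.$$
Hence $\chi(t)\le C\chi_*\log V+CN/\chi_*^2=N^{1/3+o(1)}$. ∎

## 6. Subcritical clusters are met in proportion to their sizes

Call the clusters at time $t_*$ *blocks*. A block is *large* if its size is at least $K_0=\lceil N^{0.6}\rceil$, and *small* otherwise. By Lemma 6,
$$\mathbb E\sum_{B\text{ small}}|B|^2\le CN^{1.3}.\tag{16}$$

For distinct blocks, let $\Delta_{BB'}$ be the number of switches adjacent to both, and put $\Gamma_{BB'}=\Delta_{BB'}/(\beta D)$. Give each large block the mass $m_B=|B|N^{-2/3}$, and put $\sigma_h=\sum_{B\text{ large}}m_B^h$.

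**Lemma 7.** We have
$$1/\sigma_2=\omega+o_{\mathbb P}(1),\qquad\sigma_3/\sigma_2^3=\beta+o_{\mathbb P}(1),\qquad\max m_B=o_{\mathbb P}(\sigma_2),\tag{17}$$
and
$$\mathbb E\sum_{B\ne B'\text{ large}}\Big(\Gamma_{BB'}-\frac{|B||B'|}N\Big)^2\le C\delta\chi_*^2.\tag{18}$$

*Proof of (17).* Three points lie in distinct branches at no more than one open node. Indeed, if $w$ is such a node, deleting any other node leaves two of the points connected through $w$. Summing over all blocks, it follows that
$$\mathbb E\sum_B|B|^3\ge\sum_w\mathbb P(w\text{ open})F_3(w).$$
By Lemma 4, points contribute at least $(1-C\delta)N\chi_*^3$. In the hypergraph model, switches contribute at least a further $(r-2-C\delta)N\chi_*^3$. With (3), this gives $\mathbb E\sum_B|B|^3=(\beta+O(\delta))N\chi_*^3$.

Removing small blocks by (16), we obtain
$$\mathbb E\sigma_2=(1+O(\delta))\omega^{-1},\qquad\mathbb E\sigma_3=(\beta+O(\delta))\omega^{-3}.$$
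The event that given points lie in a common large block is increasing, and such events occur disjointly for distinct blocks. So BK and (3) give
$$\operatorname{Var}\sigma_h\le\mathbb E\sigma_{2h}\le C\omega^{3-4h}\qquad(h=2,3).$$
Thus $\omega\sigma_2=1+O_{\mathbb P}(\omega^{-3/2})$ and $\omega^3\sigma_3=\beta+o_{\mathbb P}(1)$. Also $\max m_B\le\sigma_4^{1/4}=O_{\mathbb P}(\omega^{-5/4})$. This proves (17).

*Proof of (18).* Write $\tau_0=\tau(t_0)$. Let $\tilde\tau(x,y)$ be the probability at time $t_*$ that $x\to y$ and $|\mathcal C(x)|\ge K_0$. Under the monotone coupling,
$$\tilde\tau(x,y)\le(\tau(t_*)-\tau_0)(x,y)+K_0^{-1}\sum_z\mathbb P(x\to y\text{ at }t_0,\ x\to z\text{ at }t_*).$$
Split the path to $z$ at its last node on the path to $y$. By BK, the sum is at most $C\chi_*(\tau_0\bar A\tau_0)(x,y)$. By (7), $\|\tau_0\bar A\tau_0\|_F\le CN^{0.56}$, and hence
$$\|\tilde\tau\|_F\le(1+C\delta)\chi_*.$$

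We now bound the three terms in the expansion of (18). For $u\ne v$, let $M(u,v)$ count the switches adjacent to both points, and put $M(u,u)=0$. Then $\Delta_{BB'}\le\sum_{u\in B,v\in B'}M(u,v)$, and $\|M\|=D(r-1)\le(1+C\delta)\beta D/a$. By BK,
$$\mathbb E\sum_{B\ne B'\text{ large}}\Gamma_{BB'}^2\le\Big(\frac a{\beta D}\Big)^2\operatorname{tr}(M\tilde\tau M\tilde\tau)\le(1+C\delta)\chi_*^2.$$
BK also gives
$$N^{-2}\,\mathbb E\sum_{B\ne B'}|B|^2|B'|^2\le(aV\chi_*/N)^2\le(1+C\delta)\chi_*^2.$$

For the cross term, note that a switch adjacent to two blocks is closed, and its branches are then the adjacent blocks. With $p_*=t_*/(\beta D)$, Lemma 4 gives, summing over all blocks,
$$\mathbb E\sum_{B\ne B'}|B||B'|\Gamma_{BB'}=\frac{1-p_*}{\beta D}\sum_sF_2(s)\ge(1-C\delta)N\chi_*^2.$$
A block $B$ has at most $D|B|$ boundary switches. Given $B$, the other blocks adjacent to any one of them have expected total size at most $C\chi_*$. By (16), pairs containing a small block contribute at most $CN^{1.3}\chi_*=O(\delta N\chi_*^2)$. Expanding the square proves (18). ∎

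## 7. Stability of the size-biased model

Let $(m_i)$ be a finite family of positive masses, with $\sigma_h=\sum m_i^h$. For symmetric rates $\nu_{ij}\ge0$, let $G(\nu)$ contain each edge $ij$ independently with probability $1-e^{-\nu_{ij}}$.

We use **Aldous's theorem** [1, Proposition 4]: if $\sigma_3/\sigma_2^3\to1$, $q-1/\sigma_2\to\lambda$ and $\max m_i/\sigma_2\to0$, then the ordered component masses for the rates $qm_im_j$ converge to $\mathbf Z_\lambda$ in $\ell^2$.

We also use an elementary fact, compare [1, Lemma 17]. Suppose every set of one disjoint family lies in a set of a second disjoint family. Their decreasing mass sequences $\mathbf a$ and $\mathbf b$ satisfy
$$\|\mathbf b-\mathbf a\|_2^2\le\|\mathbf b\|_2^2-\|\mathbf a\|_2^2.\tag{19}$$
Indeed, the partial sums of $\mathbf b-\mathbf a$ are nonnegative, so Abel summation gives $\langle\mathbf a,\mathbf b-\mathbf a\rangle\ge0$.

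**Lemma 8.** Suppose that $\sigma_2\to0$, $\sigma_3/\sigma_2^3\to\beta$, $q-1/\sigma_2\to\lambda$ and $\max m_i/\sigma_2\to0$. Let $\Xi_{ij}=|\nu_{ij}-qm_im_j|\mathbf 1_{i\ne j}$. If $\|\Xi\|=o(\sigma_2)$, then the ordered component masses of $G(\nu)$ converge to $\beta^{-1/3}\mathbf Z_{\beta^{-2/3}\lambda}$.

*Proof.* For the graph $G^\times$ with rates $qm_im_j$, apply Aldous's theorem to the masses $\beta^{1/3}m_i$.

Let $G^-$ and $G^+$ use the minimum and the maximum of the two rates. Couple the graphs so that $G^\times$ and $G(\nu)$ both lie between $G^-$ and $G^+$. Let $\Sigma$ denote the sum of squared component masses. By (19), it suffices to show that $\Sigma(G^+)-\Sigma(G^-)\to0$ in probability. Since $\Sigma(G^-)\le\Sigma(G^\times)$ is tight, we may restrict to the event $E=\{\Sigma(G^-)\le\Lambda\}$ for a fixed $\Lambda$.

Put $U=I+(q+q^2\Lambda)mm^{\mathsf T}$, so that $\|U\|=O(1/\sigma_2)$. We claim that
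$$\mathbb P\big(E,\ i_h\leftrightarrow j_h\text{ for }0\le h\le l\text{ in distinct components of }G^-\big)\le\prod_hU(i_h,j_h).\tag{20}$$
We may assume that the sets $\{i_h,j_h\}$ are disjoint. Delete all of them and condition on the remaining graph, which on $E$ has $\Sigma\le\Lambda$. For each $h$, the vertices $i_h,j_h$ must be equal, adjacent, or both adjacent to one remaining component. These events use disjoint edge sets and have conditional probabilities at most $U(i_h,j_h)$. This proves (20).

A pair connected in $G^+$ but not in $G^-$ is joined by a path alternating between distinct components of $G^-$ and $l\ge1$ additional edges. Given $G^-$, additional edges are independent, with probabilities at most $\Xi_{ij}$. Therefore
$$\mathbb E\big[(\Sigma(G^+)-\Sigma(G^-))\mathbf 1_E\big]\le\sum_{l\ge1}m^{\mathsf T}U(\Xi U)^lm\le\sigma_2\|U\|\sum_{l\ge1}(\|\Xi\|\|U\|)^l\to0.\qquad∎$$

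## 8. Proof of Theorems 1 and 2

Proposition 5 gives the stated bounds on $p_c$.

Call a switch *red* if it is open at time $t$ but not at time $t_*$. Given the blocks, each closed switch becomes red independently with probability $\pi=(p-p_*)/(1-p_*)$. Note that $D\pi\le C\omega N^{-1/3}$.

Let $\mathcal G$ be the random intersection graph in which two large blocks are joined if they have a common red neighbour.

**Step 1: the limit for $\mathcal G$.** Give each switch an independent coin of bias $\pi$ for each pair of large blocks adjacent to it. Join a pair if one of its coins succeeds. This produces $G(\nu)$ with $\nu_{BB'}=\theta\Delta_{BB'}$, where $\theta=-\log(1-\pi)$.

Let $n_s$ be the number of large blocks adjacent to $s$. When $n_s=2$, use the same coin in $\mathcal G$ and $G(\nu)$. The graphs can then differ only if a switch with $n_s\ge3$ is red or has a successful coin. There are at most $DN$ switches, and $ra\le C$. By BK and Lemma 6, the probability of a difference is at most
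$$\pi\sum_s\mathbb E[n_s(n_s-1)(n_s-2)]\le\pi DN\Big(\frac{ra\,\chi_{K_0}(t_*)}{K_0}\Big)^3\le C\omega N^{2/3-0.9}\to0.$$

Put $q=\theta\beta DN^{1/3}$. Since $p=O(\delta)$, we have $q=\omega+\lambda+o(1)$. Also
$$\nu_{BB'}-qm_Bm_{B'}=qN^{-1/3}\big(\Gamma_{BB'}-|B||B'|/N\big).$$
By (18), $\|\Xi\|\le\|\Xi\|_F=O_{\mathbb P}(\omega^{-3/2})=o_{\mathbb P}(\sigma_2)$. With (17), the hypotheses of Lemma 8 hold in probability. Apply that lemma conditionally on the blocks, along subsequences where its hypotheses hold almost surely. The component masses of $\mathcal G$ thus converge to $\beta^{-1/3}\mathbf Z_{\beta^{-2/3}\lambda}$.

**Step 2: restoring the remaining points.** Call an ordered pair of points *lost* if they lie in one cluster at time $t$ but not in one component of $\mathcal G$. By (19), it suffices to show that the expected number of lost pairs is $o(N^{4/3})$.

Contract each block to a vertex. For a lost pair, take a shortest path through blocks and red switches. One of the following must occur:

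1. an endpoint is red;
2. the path has two consecutive red switches;
3. an endpoint lies in a small block;
4. the path has a small block in its interior.

Put $\zeta=D\pi\chi(t)$, which is at most $N^{o(1)}$ by Lemma 6. Cases 1 and 2 occur only in the cube model, where $V=DN$. By BK they contribute at most
$$2V\pi\chi(t)+VD\pi^2\chi(t)^2=N(2\zeta+\zeta^2).$$

In cases 3 and 4, condition on $B$ being a small block. Its at most $D|B|$ boundary switches are independently red with probability $\pi$. Nodes outside $B$ and its boundary keep their original law.

Because the path is shortest, it meets that boundary only where it enters or leaves $B$. Its remaining portions are disjoint and avoid $B$ and its boundary. By BK and (1), each portion, summed over its red switch and its endpoint, contributes a factor at most $D|B|\pi\cdot C\chi(t)=C|B|\zeta$. An endpoint inside $B$ contributes a factor $|B|$. By (16), these cases contribute at most
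$$(1+C\zeta)^2\,\mathbb E\sum_{B\text{ small}}|B|^2\le N^{1.3+o(1)}=o(N^{4/3}).$$
This proves the convergence in both theorems.

**Step 3: counting hyperedges.** In the hypergraph model, run the exploration of Lemma 6 without truncation. Its final value $H=H_{\mathcal C}$ is the same for all starting points in a cluster $\mathcal C$. Connectivity and the bound $D|\mathcal C|$ on the number of queries give
$$|\mathcal C|-1\le\beta e(\mathcal C)\le t|\mathcal C|+\beta|H_{\mathcal C}|.$$
By (15),
$$\mathbb E\sum_{|\mathcal C|\ge K_0}H_{\mathcal C}^2\le CN\chi(t)/K_0=o(N^{4/3}).$$
Since $t\to1$ and $\sum|\mathcal C|^2=O_{\mathbb P}(N^{4/3})$, clusters of size at least $K_0$ contribute $o_{\mathbb P}(N^{4/3})$ to $\sum(\beta e(\mathcal C)-|\mathcal C|)^2$.

With high probability every cluster has $e(\mathcal C)\le d_0|\mathcal C|$. By Lemma 6, the smaller clusters therefore contribute $O_{\mathbb P}(N^{1.3}\log^2N)$. This completes the proof. ∎
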